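\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\eq}{{\rm eq}}
\newcommand{\ac}{{\rm ac}}

\begin{document}
\title[Bergman kernels of rough metrics]{Bergman kernels of rough metrics and a converse to the theorem of Tian, Catlin and Zelditch}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Bergman kernels of the powers $L^N$ of a positive line bundle connect K\"ahler geometry with projective geometry. Most of their applications rest on the asymptotic expansion obtained by Catlin \cite{C} and Zelditch \cite{Z}, following Tian \cite{T}. That expansion concerns smooth metrics of positive curvature. It has been refined for metrics which are better than smooth \cite{X,RSV}, but the metrics produced by envelopes and Monge--Amp\`ere equations are often worse. In this paper we determine exactly which metrics have an expansion to a given order. We also show that the leading term survives, almost everywhere, for every metric.

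Let $L\to M$ be a holomorphic line bundle over a compact connected complex manifold of dimension $n$, and let $dV$ be a continuous positive volume form. Let $h$ be a measurable Hermitian metric on $L$, written $h=e^{-\varphi}$ in local holomorphic frames. We call $\varphi$ a \emph{weight}. When it makes sense, the curvature is $\omega=dd^c\varphi=\frac{i}{2\pi}\partial\bar\partial\varphi$. Let $\{S_i^N\}$ be an orthonormal basis of the holomorphic sections of $L^N$ for which $\|S\|^2=\int_M|S|^2_{h^N}dV$ is finite, and put
$$B_N(x)=\sum_i|S^N_i(x)|^2_{h^N}.$$
If $h$ and $dV$ are smooth and $\omega>0$, the theorem of Catlin and Zelditch (see also \cite[Theorem 4.1.1]{MM}) says that for all $R$ and $k$
\begin{equation}\label{CZ}
\Big\|B_N-\sum_{j<R}a_jN^{n-j}\Big\|_{C^k}=O(N^{n-R}),\qquad a_0=\frac{\omega^n}{n!\,dV}.
\end{equation}
Our first result is the following.

\begin{theo}\label{MAIN}
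Let $s>2$ be real and put $\sigma=(s-2)/2$. Assume one of the following:
\begin{itemize}
\item[(V1)] $dV$ is of class $\Lambda^{s-2}$;
\item[(V2)] $h$ is $C^2$, $\omega>0$ and $dV=\omega^n/n!$.
\end{itemize}
Then the following are equivalent.
\begin{itemize}
\item[(a)] There are bounded functions $c_j$, $0\le j<\sigma$, with $\inf c_0>0$ and
$$\sup_M\Big|B_N-\sum_{j<\sigma}c_jN^{n-j}\Big|=O(N^{n-\sigma}).$$
\item[(b)] The metric $h$ is of class $\Lambda^s$, $\omega>0$, and, if $\sigma$ is an integer, $a_\sigma\in L^\infty$.
\end{itemize}
When they hold, $c_j=a_j$. Moreover, if $h\in\Lambda^s$ and $\omega>0$, then
\begin{equation}\label{CK}
\Big\|B_N-\sum_{j<\sigma-k/2}a_jN^{n-j}\Big\|_{C^k}=O(N^{n-\sigma+k/2})
\end{equation}
for every integer $0\le k<s-2$ such that $s-k$ is not an even integer.
\end{theo}

Here $\Lambda^s$ is the H\"older--Zygmund class. It is $C^{k,\alpha}$ when $s=k+\alpha$ with $0<\alpha<1$, and is slightly larger than $C^{s-1,1}$ when $s$ is an integer. The $a_j$ are the universal differential expressions of \eqref{CZ}. For integer $\sigma$ and $h\in\Lambda^s$, the coefficient $a_\sigma$ is a priori only a distribution (\S\ref{coef}). Under (V1), statement (a) presupposes neither continuity of $h$ nor positivity of $L$.

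We record three corollaries. The first says that the hypotheses of \eqref{CZ} are necessary.

\begin{cor}\label{CONV}
Suppose that $dV$ is smooth, or that {\rm (V2)} holds. Then $B_N$ has a complete uniform expansion $\sum c_jN^{n-j}$, with bounded coefficients and $\inf c_0>0$, if and only if $h$ is smooth and $\omega>0$.
\end{cor}

The second concerns the leading term, for the volume form used in \cite{T,Z}.

\begin{cor}\label{LOW}
Assume {\rm (V2)}. For $0<\alpha<1$, one has $B_N=N^n+O(N^{n-\alpha/2})$ uniformly if and only if $h\in C^{2,\alpha}$. One has $B_N=N^n+O(N^{n-1})$ uniformly if and only if $h\in\Lambda^4$ and the scalar curvature of $\omega$ is bounded.
\end{cor}

The third is Tian's approximation theorem without loss of derivatives. Let $\Phi_N=[S^N_0:S^N_1:\cdots]$ be the Kodaira map, and let
$$u_N=\varphi+\frac1N\log(N^{-n}B_N),\qquad\text{so that}\qquad dd^cu_N=\frac1N\Phi_N^*\omega_{FS}.$$

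\begin{cor}\label{TIAN}
Let $s>2$, $h\in\Lambda^s$, $\omega>0$ and $dV\in\Lambda^{s-2}$. Then $u_N-\varphi\to0$ in $\Lambda^t$ for every $t<s$. For $\lfloor s\rfloor-1<t<s$ one has $\|u_N-\varphi\|_{\Lambda^t}=O(N^{-(s-t)/2})$.
\end{cor}

B\l ocki and Darvas \cite[\S1.1]{BD} conjectured that for potentials in $C^{m,\alpha}$ the convergence holds in $C^{m',\alpha'}$ whenever $m'+\alpha'<m+\alpha$. Corollary \ref{TIAN} proves this for K\"ahler potentials with $m+\alpha>2$. They proved $C^{1,\alpha}$ convergence when $\omega$ is bounded above and below, and they point out that earlier methods need five or six derivatives (see \cite{T,DMN}). Zhou \cite{Zh} obtained uniform rates under sectional curvature bounds. We know of no earlier result that deduces regularity of $h$ from the expansion.

Our second theorem makes no hypothesis on $M$, $L$ or $h$. We now allow $\varphi$ to be infinite on a null set. Let $\varphi_\eq$ be the largest plurisubharmonic (psh) weight with $\varphi_\eq\le\varphi$ almost everywhere, and let $D=\{\varphi_\eq=\varphi\}$. If there is no such weight, put $\varphi_\eq=-\infty$ and $D=\emptyset$. Let $\omega_\ac$ be the absolutely continuous part of the current $dd^c\varphi_\eq$. It is a form defined almost everywhere.

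\begin{theo}\label{AE}
For every measurable metric on every holomorphic line bundle over a compact complex manifold,
$$\lim_{N\to\infty}N^{-n}B_N(x)=\mathbf 1_D(x)\,\frac{\omega_\ac^n}{n!\,dV}(x)\qquad\text{for almost every }x.$$
At almost every $x$ where the limit is positive, $N^{-1}\Phi_N^*\omega_{FS}(x)\to\omega_\ac(x)$.
\end{theo}

In particular $N^{-n}B_N\to (dd^c\varphi)_\ac^n/(n!\,dV)$ almost everywhere for every singular metric of semipositive curvature. Berman \cite{Be} proved almost everywhere convergence for $C^2$ metrics on projective manifolds. For rougher metrics the known results give weak convergence of the measures $N^{-n}B_NdV$: see \cite{BBW} for continuous metrics, \cite{DX} for partial Bergman kernels and \cite{BD} for psh weights of full mass. Pointwise expansions are known where a singular metric is smooth \cite{HM}. Theorem \ref{AE} is in the spirit of the theorem of M\'at\'e, Nevai and Totik on Christoffel functions \cite{MNT}. The convergence need not hold in $L^1$: for $\varphi=\log\max(1,|z|^2)$ on $O(1)\to\mathbb P^1$ the limit is $0$, while $\int B_NdV=N+1$.

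We leave two borderline questions open. Theorem \ref{MAIN} does not characterize uniform convergence without a rate, and Theorem \ref{AE} does not treat the Fubini--Study forms where the limit vanishes.

Both proofs take place at the scale $N^{-1/2}$. In \S3 we compare the Bergman kernel with a perturbation of the Bargmann--Fock kernel. The formal construction is that of \cite{DLM,HKSX}. What we need from it is an error that is linear in the distance from $\varphi$ to a polynomial. This gives (b)$\Rightarrow$(a). For the converse, Richardson extrapolation in $N$ turns (a) into an approximation of $\varphi$ by smooth weights with error $O(N^{-s/2})$. Two iterations of Campanato type then yield the regularity. Theorem \ref{AE} follows Berman's scaling method, with two additions: a growth estimate at density points of $D$, and the fact that a psh weight is touched from below by a strictly psh one at almost every nondegenerate point.

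\section{From line bundle to Fock space}

Throughout, $\e=N^{-1/2}$. We fix a smooth weight $\varphi_0$ and a finite atlas of coordinate balls, with frames of $L$, such that slightly smaller balls still cover $M$. In \S\S3--4 the point $x$ lies in one of the smaller balls, and constants are independent of $x$ and $N$. We write $B_R$ for the ball of radius $R$ about $0\in\C^n$ when the subscript is $R$, $r$ or a multiple of these.

\subsection{Rescaling}
Centre the coordinates at $x$ and write $dV=\rho\,d\lambda$, with $\lambda$ Lebesgue measure. If a section $S$ is given in the frame by the function $F$, its \emph{rescaled function} is $g(w)=\e^nF(\e w)$. The part of $\|S\|^2$ coming from $|z|<\e R$ is
$$\int_{B_R}|g|^2W\,d\lambda,\qquad W(w)=e^{-N\varphi(\e w)}\rho(\e w).$$
Let $g_i$ be the rescaled function of $S_i^N$ and put $K_N(w,v)=\sum g_i(w)\overline{g_i(v)}$. Then
$$K_N(v,v)=\sup_{\|S\|\le1}|g(v)|^2=e^{Nu_N(\e v)},\qquad N^{-n}B_N(\e v)=K_N(v,v)e^{-N\varphi(\e v)}.$$
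In particular $u_N$ is a psh weight, unless it is identically $-\infty$.

A change of frame subtracts the same pluriharmonic function from all weights. Given a real polynomial $P$ approximating $\varphi$ at $x$, we pass to the \emph{normal frame}, in which
$$P=H+P_3+P_4+\cdots.$$
Here $H(w)=H(w,w)$ is a Hermitian form and $P_k$ is homogeneous of degree $k$. For $H>0$, the Fock space of entire functions in $L^2(e^{-H}d\lambda)$ has the reproducing kernel
\begin{equation}\label{fock}
k_v(w)=\pi^{-n}(\det H)\,e^{H(w,v)}.
\end{equation}
If $H\ge0$ is degenerate, the Fock space is zero and \eqref{fock} remains valid.

\subsection{The $L^2$ estimate}
We use the H\"ormander--Demailly estimate \cite{D} in the following form. Let $M$ be projective with a K\"ahler form $\omega_0$. Let $\psi$ be a possibly singular weight with $dd^c\psi\ge c\,\omega_0$, $c>0$. Then for large $N$ and every smooth section $\xi$ of $L^N$ there is a holomorphic section $S$ with
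\begin{equation}\label{hor}
\int_M|\xi-S|^2e^{-N\psi}\omega_0^n\le\frac CN\int_M|\bar\partial\xi|^2e^{-N\psi}\omega_0^n.
\end{equation}

\subsection{H\"older--Zygmund classes}
We recall some standard facts \cite{Tr}. For a continuous weight $\varphi$, an integer $m$ and $0<r\le1$, put
$$E_m(r)=r^m+\inf_\psi\big(\|\varphi-\psi\|_{C^0}+r^m\|\psi-\varphi_0\|_{C^m}\big),$$
where $\psi$ runs over the smooth weights. This is increasing in $r$. For $0<t<m$, one has $\varphi\in\Lambda^t$ if and only if $E_m(r)=O(r^t)$.

Choose $\psi_r$ for which the bracket is at most $E_m(r)$. Interpolation gives
\begin{equation}\label{tele}
\|\psi_r-\psi_{r/2}\|_{C^k}\le Cr^{-k}E_m(r),\qquad 0\le k\le m.
\end{equation}
Summing over dyadic scales, for $m\geq 2$,
\begin{equation}\label{sharp}
\|\varphi-\psi_r\|_{C^2}\le Cr^{-2}E_m^\sharp(r),\qquad E_m^\sharp(r):=\sum_{j\ge0}4^jE_m(2^{-j}r).
\end{equation}

In a chart we also use convolutions $f_r=f*\zeta_r$, where $\zeta\in C_c^\infty$ has integral $1$ and vanishing moments of orders $1,\dots,m-1$. For $f\in\Lambda^t$ with $0<t<m$,
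\begin{equation}\label{moll}
\|f-f_r\|_{C^k}\le Cr^{t-k}\quad(k<t),\qquad \|f_r\|_{C^k}\le Cr^{t-k}\quad(k>t).
\end{equation}
Also $\|f_r\|_{C^k}\le C\log(2/r)$ if $k=t$, and $\|f-f_r\|_{\Lambda^{t'}}\le Cr^{t-t'}$ for $0<t'<t$.

\section{Parametrix for the Bergman kernel of a rough metric}

In this section $\varphi$ is $C^2$ and $\omega>0$, so $M$ is projective. Fix an integer $m\ge3$. Let $P=H+P_3+\dots+P_{m-1}$ and $Q=Q_0+\dots+Q_{m-3}$ be real polynomials, split into homogeneous parts, with $H>0$ and $Q_0>0$. They will approximate $\varphi$ and $\rho$.

\subsection{Construction}
Define real polynomials $q_j(w)$ by the formal identity
$$Q(\e w)\exp\Big(-\sum_{k\ge3}\e^{k-2}P_k(w)\Big)=\sum_{j\ge0}\e^jq_j(w).$$
Let $D_j=\partial/\partial w_j-\partial H/\partial w_j$. The functions $\partial H/\partial w_j$ span the linear forms in $\bar w$. By induction on the degree in $\bar w$, every $G\in\C[w,\bar w]\,k_v$ can therefore be written as
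\begin{equation}\label{red}
G=\Pi G+\sum_jD_jG_j,\qquad \Pi G\in\C[w]\,k_v,\quad G_j\in\C[w,\bar w]\,k_v.
\end{equation}
Integration by parts shows that $\Pi$ is the orthogonal projection onto the Fock space. Since $q_0=Q_0$ is a positive constant, the equations
$$\sum_{i+j=l}\Pi(q_if_j)=\begin{cases}k_v,&l=0,\\0,&l\ge1,\end{cases}$$
determine recursively functions $f_j=p_j(w,\bar v)k_v(w)$ with $p_j$ a polynomial.

Assign the \emph{order} $k-2$ to the coefficients of $P_k$, and the order $k$ to those of $Q_k$, $k\ge1$. Then $q_j$ and $p_j$ are polynomials in these coefficients, homogeneous of order $j$, and they depend smoothly on $(H,Q_0)$.

\begin{prop}\label{PAR}
Let $R=\log N$ and $A,\Omega\ge1$. Suppose that $Q_0$ and the eigenvalues of $H$ lie in $[A^{-1},A]$, and that the other coefficients of $P$ and $Q$ are bounded by $\Omega$. Suppose that
$$N|\varphi-P|(\e w)+|\rho-Q|(\e w)\le\eta(1+|w|)^m\qquad\text{for }|w|\le R,$$
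and that $(\eta+\Omega\e)R^m\le1$. Put $\delta=\eta+(\Omega\e)^{m-2}$. Then for large $N$ and $|w|,|v|\le1$,
$$\Big|K_N(w,v)-\sum_{j\le m-3}\e^jp_j(w,\bar v)k_v(w)\Big|\le C\delta .$$
The constant does not depend on $P,Q,\Omega,\eta$.
\end{prop}

\begin{proof}
A term of order $j$ multiplied by $\e^j$ has coefficients $O((\Omega\e)^j)$. On $B_R$, both $N(\varphi-P)(\e w)$ and $\sum\e^{k-2}P_k(w)$ are bounded. Hence $W$ is comparable to $e^{-H}$ there, and Taylor's formula gives
$$\Big|We^{H}-\sum_{j\le m-3}\e^jq_j\Big|\le C\delta(1+|w|)^C\quad\text{on }B_R.$$
Put $f=\sum_{j\le m-3}\e^jf_j$ and $G=\sum_{i+j\le m-3}\e^{i+j}q_if_j$. Then $|fWe^H-G|\le C\delta e^{C|w|}$ on $B_R$. Also $\Pi G=k_v$, so \eqref{red} gives $G=k_v+\sum D_jG_j$. All of $f$, $G$, $G_j$ are $O(e^{C|w|})$.

Let $\chi$ be a smooth cutoff, radial about $v$, with bounded gradient, equal to $1$ for $|w-v|\le R/4$ and to $0$ for $|w-v|\ge R/2$. Let $\xi$ be the smooth section with rescaled function $\chi f$. Let $S$ be a holomorphic section with $\|S\|\le1$ and rescaled function $g$. Then $\int_{B_R}|g|^2e^{-H}\le C$, so $|g(v)|\le C$. By the Cauchy--Schwarz inequality,
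$$\langle S,\xi\rangle=\int\chi g\bar fW=\int\chi g\,\overline{k_v}\,e^{-H}+\sum_j\int\chi g\,\overline{D_jG_j}\,e^{-H}+O(\delta).$$
Each integral in the sum equals $-\int(\partial\chi/\partial\bar w_j)g\,\overline{G_j}e^{-H}=O(e^{-cR^2})$. In the first integral put $w=v+y$. The integrand becomes the product of the holomorphic function $g(v+y)e^{-H(y,v)}$ with $\pi^{-n}(\det H)\chi e^{-H(y)}$, which is invariant under $y\mapsto e^{i\theta}y$. So this integral equals $g(v)(1+O(e^{-cR^2}))$. Since $e^{-cR^2}\le C\delta$, we obtain
$$|\langle S,\xi\rangle-g(v)|\le C\delta.$$

Thus the orthogonal projection of $\xi$ onto the holomorphic sections is within $C\delta$ of the section representing the functional $S\mapsto g(v)$. That section has rescaled function $K_N(\cdot,v)$. By \eqref{hor}, $\xi$ is within $Ce^{-cR^2}$ of its projection. Hence the holomorphic function $f-K_N(\cdot,v)$ has $L^2$ norm at most $C\delta$ on $|w|<2$. The mean value inequality finishes the proof.
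\end{proof}

\subsection{The coefficients}\label{coef}
Define polynomials $b_j(w)$, homogeneous of order $j$, by the formal identity
$$e^{-NP(\e w)}\sum_j\e^jp_j(w,\bar w)k_w(w)=\sum_j\e^jb_j(w).$$
The error in Proposition \ref{PAR} is holomorphic in $(w,\bar v)$. By Cauchy's estimates,
\begin{equation}\label{diag}
K_N(w,w)e^{-NP(\e w)}=\sum_{j\le m-3}\e^jb_j(w)+O(\delta)\quad\text{in }C^m(|w|\le\tfrac12).
\end{equation}

Every pair $(P,Q)$ is the jet of smooth positive data on $O(1)\to\mathbb P^n$. To see this, arrange that $H=|z|^2$ and glue $P$ to $\log(1+|z|^2)$ with a cutoff on a small ball. For smooth data we may take $\eta=C\e^{m-2}$ and $\Omega=C$. Comparing \eqref{diag} with \eqref{CZ} at the point $\e w$ then gives, for $j\le m-3$,
\begin{equation}\label{ident}
b_j(w)=\sum_{2i+k=j}\big(\text{the term of degree $k$ in the Taylor series of $a_i$ at $0$}\big)(w).
\end{equation}
This has three consequences.

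First, $a_i=b_{2i}(0)$ is a universal function $a_i[\varphi,\rho]$ of the $(2i+2)$-jet of $\varphi$ and the $2i$-jet of $\rho$. This defines $a_i$ for data of finite regularity.

Second, let $s=2\sigma+2$ with $\sigma\ge1$ an integer. Since $a_\sigma$ is homogeneous of order $2\sigma$,
\begin{equation}\label{top}
a_\sigma=\sum_{|\gamma|=s}A_\gamma\partial^\gamma\varphi+\sum_{|\gamma|=s-2}A'_\gamma\partial^\gamma\rho+a'.
\end{equation}
Here $A_\gamma,A'_\gamma$ are smooth functions of $(\partial\bar\partial\varphi,\rho)$, and $a'$ involves only derivatives of lower order. If $\varphi\in\Lambda^s$ and $\rho\in\Lambda^{s-2}$, then $a'$ is continuous. Each remaining term is a $C^1$ function times a first derivative of a continuous function. So $a_\sigma$ is a distribution. It depends continuously on $(\varphi,\rho)\in C^{s-1}\times C^{s-3}$, and hence is globally defined.

Third, $\deg b_j\le j$, and $b_0$ is a positive constant. So the coefficient of $\e^j$ in $\log\sum\e^ib_i$ also has degree at most $j$. The logarithm of the left side of \eqref{diag} is $N(u_N-P)(\e w)$. It therefore differs from a polynomial of degree at most $m-3$ by $O(\delta)$ in $C^m$. Under the hypotheses of Proposition \ref{PAR} we conclude that
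\begin{equation}\label{bern}
|\partial^\gamma(u_N-P)(0)|\le C\e^{2-|\gamma|}\delta,\qquad m-2\le|\gamma|\le m.
\end{equation}

\section{Proof of Theorem \ref{MAIN}}

From now on $m=\lfloor s\rfloor+1$.

\subsection{The expansion}\label{direct}
Assume that $\varphi\in\Lambda^s$ and $\omega>0$. Under either (V1) or (V2) we have $\rho\in\Lambda^{s-2}$. Let $P$ and $Q$ be the Taylor polynomials at $x$ of the convolutions $\varphi_\e$ and $\rho_\e$, of degrees $m-1$ and $m-3$. By \eqref{moll} and Taylor's formula, Proposition \ref{PAR} applies with $\eta=C\e^{s-2}$ and $\Omega=C\log N$. Since $m>s$, we have $\delta\le C\e^{s-2}$.

Again by \eqref{moll}, the derivatives of $N(\varphi-P)(\e w)$ of order less than $s$ are $O(\e^{s-2})$ at $w=0$. So \eqref{diag} and \eqref{ident} give, for $|\gamma|=k<s-2$,
\begin{equation}\label{exp}
\partial^\gamma(N^{-n}B_N)(x)=\sum_{2i+k\le s-2}N^{-i}\partial^\gamma a_i[\varphi_\e,\rho_\e](x)+O(\e^{s-2-k}).
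\end{equation}
If $2i+k<s-2$, then \eqref{moll} gives $\partial^\gamma a_i[\varphi_\e,\rho_\e]=\partial^\gamma a_i+O(\e^{s-2-2i-k})$. We may thus replace these terms by $N^{-i}\partial^\gamma a_i$. A term with $2i+k=s-2$ occurs only when $s-k$ is an even integer, and it is $O(\e^{s-2-k}\log N)$. Applying this to all derivatives of order at most $k$ proves \eqref{CK}. It also shows that $c_j=a_j$ if (a) holds, and that (a) does hold when $\sigma$ is not an integer.

Now let $\sigma$ be an integer. If $A$ is $C^1$ and $f$ is continuous, then
$$A(x)(\partial f*\zeta_\e)(x)-\big((A\partial f)*\zeta_\e\big)(x)=-\int f(y)\,\partial_y\big[(A(x)-A(y))\zeta_\e(x-y)\big]\,dy=O(1).$$
Evaluating the coefficients in \eqref{top} at $(\varphi_\e,\rho_\e)$ rather than at $(\varphi,\rho)$ changes them by $O(\e^{s-2})$. The top derivatives of $\varphi_\e$ and $\rho_\e$ are $O(\log N)$. Hence $a_\sigma[\varphi_\e,\rho_\e]=a_\sigma*\zeta_\e+O(1)$, and \eqref{exp} becomes
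$$N^{-n}B_N=\sum_{j<\sigma}a_jN^{-j}+N^{-\sigma}\,a_\sigma*\zeta_\e+O(N^{-\sigma}).$$
So (a) holds if and only if $a_\sigma*\zeta_\e$ is uniformly bounded, that is, if and only if $a_\sigma\in L^\infty$.

It remains to show that (a) implies $\varphi\in\Lambda^s$ and $\omega>0$. We assume (a) in \S\S\ref{extra}--\ref{noloss}.

\subsection{Extrapolation}\label{extra}
For large $N$ we have $C^{-1}\le N^{-n}B_N\le C$. So the $u_N$ are smooth psh weights. Taking logarithms in (a), we find bounded functions $d_j$ with
$$u_N=\varphi+\sum_{j<\sigma}d_jN^{-j-1}+O(N^{-s/2})$$
uniformly on $M$. In particular $\varphi$ is continuous and psh. Let $p=\lceil\sigma\rceil+1$. Solving a Vandermonde system, choose $\lambda_1,\dots,\lambda_p$ with $\sum\lambda_i=1$ and $\sum\lambda_ii^{-j-1}=0$ for $0\le j<\sigma$. Then $U_N=\sum\lambda_iu_{iN}$ is a smooth weight, and
\begin{equation}\label{rich}
\|\varphi-U_N\|_{C^0}\le CN^{-s/2}.
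\end{equation}

\subsection{Regularity with a loss}\label{loss}
Let $e(x,r)$ be the uniform distance from $\varphi$ to the real affine functions on the coordinate ball $B(x,r)$.

\begin{lem}\label{CAUCHY}
There is $c>0$ such that, if $N$ is large and $e(x,r)\le1/N$, then $|\partial^\gamma U_N|\le C_\gamma N^{-1}r^{-|\gamma|}$ on $B(x,cr)$ for all $|\gamma|\ge2$.
\end{lem}

\begin{proof}
Affine functions are pluriharmonic, so after a change of frame $|\varphi|\le1/N$ on $B(x,r)$. For $1\le i\le p$, the function $e^{iNu_{iN}}=(iN)^{-n}B_{iN}e^{iN\varphi}$ then lies in $[C^{-1},C]$ on this ball. It is a sum of squares $\sum|F_l(z)|^2$ of holomorphic functions. Its polarization $\sum F_l(z)\overline{F_l(z')}$ is holomorphic in $(z,\bar z')$, and is bounded by $C$ by the Cauchy--Schwarz inequality. By Cauchy's estimates, on $B(x,2cr)^2$ it differs from its value at $(x,x)$ by at most half of that value. So it has a bounded holomorphic logarithm there. Apply Cauchy's estimates to the logarithm.
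\end{proof}

By Lemma \ref{CAUCHY}, \eqref{rich} and Taylor's formula, $e(x,r)\le1/N$ implies
$$e(x,\theta r)\le C_1\theta^2N^{-1}+C_1N^{-s/2}\qquad(0<\theta\le c).$$
Fix $0<\beta<2$. Choose $\theta$ with $C_1\theta^2\le\theta^\beta/4$. Since $s>2$, we can then choose a large $N_1$ with $C_1N_1^{1-s/2}\le\theta^\beta/4$. For $N\ge N_1$,
$$e(x,r)\le\frac1N\quad\Longrightarrow\quad e(x,\theta r)\le\frac{\theta^\beta}{2N}\le\frac1{\lceil\theta^{-\beta}N\rceil}.$$
By uniform continuity there is $r_1>0$ with $e(x,r_1)\le1/N_1$ for all $x$. Iterating gives $e(x,r)\le Cr^\beta$. We may therefore use Lemma \ref{CAUCHY} with $r$ a small multiple of $N^{-1/\beta}$. This yields
$$\|U_N-\varphi_0\|_{C^k}\le C_{k,\beta}N^{k/\beta}\qquad\text{for all }k\text{ and all }0<\beta<2.$$

Let $0<t<s$ and $b=s/(2t)>1/2$. Choose $\beta<2$ with $1/\beta<b$, and then $k>t$ with $k(b-1/\beta)\ge s/2$. For $r=N^{-b}$, the weight $U_N$ shows that $E_k(r)\le CN^{-s/2}=Cr^t$. Thus
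\begin{equation}\label{almost}
\varphi\in\Lambda^t\quad\text{for every }t<s.
\end{equation}
In particular $\varphi$ is $C^2$ and psh. Theorem \ref{AE}, whose proof is independent of this section, gives $\omega^n=n!\,c_0\,dV$ almost everywhere. By continuity $\omega>0$ everywhere.

\subsection{Removal of the loss}\label{noloss}
Write $E=E_m$. Let $P$ now be the Taylor polynomial of degree $m-1$ at $x$ of the weight $\psi_\e$ of \S2.3. By \eqref{tele} and \eqref{almost}, its coefficients are $O(\e^{-\kappa})$ for every $\kappa>0$. By \eqref{sharp} and Taylor's formula, for $|w|\le\log N$,
$$N|\varphi-P|(\e w)+|\partial\bar\partial(\varphi-P)|(\e w)\le C\e^{-2}E^\sharp(\e)(1+|w|)^m.$$

Under (V1), choose $Q$ as in \S\ref{direct}. Under (V2) we have $\rho=\pi^{-n}\det(\varphi_{j\bar k})$. We then let $Q$ be the Taylor polynomial of degree $m-3$ of $\pi^{-n}\det(P_{j\bar k})$. The truncation error is $O(\e^{m-2-\kappa}|w|^{m-2})$ for every $\kappa>0$.

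In both cases Proposition \ref{PAR} applies with
$$\eta=C\big(\e^{-2}E^\sharp(\e)+\e^{s-2}\big),\qquad\Omega=\e^{-\kappa},$$
where $\kappa>0$ is so small that $(\Omega\e)^{m-2}\le\e^{s-2}$. Its smallness hypothesis holds because, by \eqref{almost}, $\eta=O(\e^{t-2})$ for $2<t<s$. Since $\deg P<m$, \eqref{bern} gives
$$\|u_N-\varphi_0\|_{C^m}\le C\e^{-m}\big(E^\sharp(\e)+\e^s\big).$$
As $E^\sharp$ is increasing, the same bound holds for $U_N$. Given a small $r$, choose $N$ with $\e\le r\le2\e$ and use $U_N$ as a competitor in the definition of $E$. With \eqref{rich} we get
\begin{equation}\label{rec}
E(\theta r)\le C\theta^mE^\sharp(r)+Cr^s\qquad(0<\theta\le1,\ 0<r\le r_0),
\end{equation}
with $C$ independent of $\theta$.

Fix $2<t<s$. For $0<\tau<1$ put
$$\mu_\tau(r)=r^t\max(r,\tau)^{s-t},\qquad Y_\tau=\sup_{0<r\le1}E(r)/\mu_\tau(r).$$
By \eqref{almost}, $Y_\tau$ is finite. We have $\mu_\tau(r)\ge r^s$, and $\theta^s\mu_\tau(r)\le\mu_\tau(\theta r)\le\theta^t\mu_\tau(r)$ for $\theta\le1$. Since $t>2$, it follows that $E^\sharp(r)\le CY_\tau\mu_\tau(r)$, with $C$ independent of $\tau$. We use \eqref{rec} for radii below $\theta r_0$ and the bound $E\le E(1)$ for larger ones. The result is
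$$Y_\tau\le C_2\theta^{m-s}Y_\tau+C(\theta).$$
Choose $\theta$ with $C_2\theta^{m-s}\le1/2$. Then $Y_\tau\le2C(\theta)$ for all $\tau$. Letting $\tau\to0$ gives $E(r)=O(r^s)$, so $\varphi\in\Lambda^s$. By \S\ref{direct} the proof is complete. \qed

\subsection{Proof of Corollaries \ref{CONV} and \ref{LOW}}
For Corollary \ref{CONV}, apply Theorem \ref{MAIN} with every $s$. For Corollary \ref{LOW}, take $s=2+\alpha$ and $s=4$. Under (V2) we have $a_0=1$, and $a_1$ is a nonzero constant multiple of the scalar curvature \cite{L}. For $h\in\Lambda^4$ this identity holds in the sense of distributions, by the continuity noted after \eqref{top}. \qed

\subsection{Proof of Corollary \ref{TIAN}}
Work in a chart, with $P$ as in \S\ref{direct}. By \eqref{bern} and \eqref{moll}, the derivatives of $u_N-\varphi_\e$ of order $k=m-2$ and $k=m$ are $O(\e^{s-k})$. The function itself is $O(\e^2)$, and $s-m+2<2$. Hence $\|u_N-\varphi_\e\|_{C^k}\le C\e^{s-k}$ for these two values of $k$. Interpolation gives $\|u_N-\varphi_\e\|_{\Lambda^t}\le C\e^{s-t}$ for $m-2<t<s$. The same bound holds for $\varphi-\varphi_\e$. \qed

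\section{Proof of Theorem \ref{AE}}

Constants may now depend on the point $x$.

\subsection{Outside the contact set}\label{outside}
Psh weights $\psi$ normalized by $\sup(\psi-\varphi_0)=0$ form a bounded set in $L^1$. So a family of psh weights that is bounded above on a fixed set of positive measure is bounded above on $M$. Together with Choquet's lemma, this shows that $\varphi_\eq$ is well defined.

By Siegel's lemma, $\int B_NdV\le\dim H^0(M,L^N)\le CN^n$. Hence $\sum_NN^{-n-2}B_N$ is finite almost everywhere. It follows that $\limsup u_N\le\varphi$ almost everywhere, and that the $u_N-\varphi_0$ are uniformly bounded above on some set of positive measure. Therefore
\begin{equation}\label{crude}
u_N\le\varphi_0+C\quad\text{on }M.
\end{equation}
The upper regularization of $\limsup u_N$ is psh or identically $-\infty$, and it equals $\limsup u_N$ almost everywhere. So $\limsup u_N\le\varphi_\eq$. Since $N^{-n}B_N=e^{N(u_N-\varphi)}$, we see that $B_N\to0$ exponentially at almost every point outside $D$.

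\subsection{The upper bound}
We use the following theorem \cite[\S4]{ABC}. If $\psi\in L^1_{\rm loc}$ and $\Delta\psi$ is a measure, then at almost every $x$ there is a polynomial $T$ of degree at most $2$ such that the mean of $|\psi-T|$ over $B(x,r)$ is $o(r^2)$. We call $T$ the \emph{$2$-jet} of $\psi$ at $x$.

For psh $\psi$ we have $T(x)=\psi(x)$. By Lebesgue's differentiation theorem, $dd^cT=(dd^c\psi)_\ac(x)$ at almost every $x$. If two functions have $2$-jets at $x$ and agree on a set of density $1$ at $x$, then their $2$-jets coincide.

Thus almost every $x\in D$ is a density point of $D$ at which $\varphi_\eq$ has a $2$-jet whose Levi form represents $\omega_\ac(x)$. Fix such a point and pass to the normal frame. The jet is then a Hermitian form $H\ge0$, and $\varphi(x)=0$. We must prove that $K_N(0,0)\to k_0(0)/\rho(0)$.

\begin{lem}\label{UP}
The functions $K_N(v,v)$ are locally uniformly bounded on $\C^n$, and $\limsup K_N(v,v)\le k_v(v)/\rho(0)$ for every $v$.
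\end{lem}

\begin{proof}
Choose $r_0$ so that, for $r\le r_0$, the mean of $|\varphi_\eq|$ over $B_r$ is at most $Cr^2$ and $\lambda(B_r\setminus D)\le\frac18 4^{-n}\lambda(B_r)$. Let $g$ be the rescaled function of a section of norm at most $1$, and put $\nu(R)=\sup_{B_R}\log^+|g|^2$. At points with $\e w\in D$,
$$\log^+|g(w)|^2\le|g(w)|^2e^{-N\varphi(\e w)}+N|\varphi_\eq(\e w)|.$$
At the other points of $B_{2R}$ we use the bound $\nu(2R)$. Since $\log^+|g|^2$ is subharmonic, $\nu(R)$ is at most $4^n$ times its mean over $B_{2R}$. Therefore
$$\nu(R)\le CR^2+\tfrac18\nu(2R)\qquad(1\le R\le r_0/2\e).$$
By \eqref{crude}, $\nu(r_0/\e)\le CN$. Iterate until $2^jR$ lies in $(r_0/2\e,r_0/\e]$. This gives
$$\nu(R)\le CR^2+C(\e R)^3N\le C'R^2,$$
which proves the first assertion.

Choose sections of norm at most $1$ with $|g_N(v)|^2=K_N(v,v)$. Every subsequence of $(g_N)$ has a further subsequence converging locally uniformly to an entire function $g$. Since $x$ is a density point of $D$, we have $N\varphi(\e w)\to H(w)$ locally in measure. Fatou's lemma gives $\rho(0)\int|g|^2e^{-H}\le1$. Hence $|g(v)|^2\le k_v(v)/\rho(0)$.
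\end{proof}

This proves the theorem at the points where $\det H=0$.

\subsection{Touching from below}
We may now assume that $\int\omega_\ac^n>0$. By Popovici's theorem \cite{P}, the volume of $L$ is the supremum of $\int T_\ac^n$ over the closed positive currents $T\in c_1(L)$. So $L$ is big, and there is a modification $\pi:M'\to M$ with $M'$ projective. Sections of $\pi^*L^N$ descend to $M$, and $\pi$ is biholomorphic outside a null set. Let $\omega_0$ be a K\"ahler form on $M'$. Then $\pi^*dV\le C\omega_0^n$. We work on $M'$ and omit $\pi$ from the notation.

\begin{lem}\label{TOUCH}
For almost every $x$ with $\omega_\ac(x)>0$ there is a weight $\psi\le\varphi_\eq$ which has the same $2$-jet as $\varphi_\eq$ at $x$ and satisfies $dd^c\psi\ge c\,\omega_0$ for some $c>0$.
\end{lem}

\begin{proof}
For a smooth closed form $\theta$ in a big class and a $\theta$-psh function $f$, let $\theta_f^n$ denote the non-pluripolar Monge--Amp\`ere measure. The non-pluripolar product is positive and multilinear \cite{BEGZ}. We use four known facts.
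\begin{itemize}
\item[(i)] If $f'\le f$ are $\theta$-psh, then $\int\theta_{f'}^n\le\int\theta_f^n$ \cite{WN}.
\item[(ii)] If $f'\le f$ are $\theta$-psh, then $\theta_{f'}^n\le\theta_f^n$ on $\{f'=f\}$ \cite[Lemma 2.9]{DDL2}.
\item[(iii)] If $f$ is quasi-psh and there is a $\theta$-psh function below $f$, then the largest one, $f'$, has $\theta_{f'}^n$ carried by $\{f'=f\}$ \cite[Theorem 2.7]{DDL2}.
\item[(iv)] If $\int\theta_f^n>0$ and $f''\ge f$ is $\theta$-psh, then there are $b>1$ and a $\theta$-psh $f'$ with $f'+(b-1)f''\le bf$ \cite[Lemma 4.3]{DDL1}.
\end{itemize}

Put $\theta=dd^c\varphi_0$ and $f=\varphi_\eq-\varphi_0$. We first note that $\theta_f^n\ge\omega_\ac^n$. For a bounded psh function, this inequality follows by convolving with a positive radial kernel and using Fatou's lemma and the Bedford--Taylor convergence theorem \cite{BT}. In general, apply the bounded case to $\max(\varphi_\eq,-k)$ in a chart. On $\{\varphi_\eq>-k\}$ this function has the same $2$-jets as $\varphi_\eq$ almost everywhere, and the same Monge--Amp\`ere measure. Then let $k\to\infty$.

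In particular $V=\int\theta_f^n>0$. Let $f^*$ be the potential of a K\"ahler current in the class of $\theta$. Apply (iv) with $f''=\max(f,f^*)$, and put $\tilde f=(f'+(b-1)f^*)/b$. Then $\tilde f\le f$ and $\theta+dd^c\tilde f$ is a K\"ahler current (compare \cite{DX}). Rescaling $\omega_0$, we may assume that $\theta+dd^c\tilde f\ge2\omega_0$.

For $0<t<1$ put $\theta^t=\theta-t\omega_0$, whose class is big. The function $(1-t)f+t\tilde f$ lies below $f$, and
$$\theta^t+dd^c\big((1-t)f+t\tilde f\big)\ge(1-t)(\theta+dd^cf).$$
Let $f_t$ be the largest $\theta^t$-psh function below $f$, and put $Z_t=\{f_t=f\}$. By (ii), multilinearity, (iii) and (i),
$$\int_{Z_t}\theta_f^n\ \ge\ \int_{Z_t}\theta_{f_t}^n\ \ge\ \int_{Z_t}(\theta^t)_{f_t}^n\ =\ \int_{M'}(\theta^t)_{f_t}^n\ \ge\ (1-t)^nV.$$
So $\theta_f^n$, and hence $\omega_\ac^n$, is carried by $\bigcup_jZ_{1/j}$. Almost every point of $Z_{1/j}$ is a density point at which both $f$ and $f_{1/j}$ have $2$-jets. At such a point take $\psi=\varphi_0+f_{1/j}$.
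\end{proof}

\subsection{The lower bound}
Let $x$ be as in Lemmas \ref{UP} and \ref{TOUCH}, with $H>0$. The psh functions $\Psi_N(w)=N\psi(\e w)$ converge to $H$ in $L^1_{\rm loc}(\C^n)$. Hence they are locally uniformly bounded above. By the Demailly--Koll\'ar theorem \cite[Theorem 0.2]{DK}, $L^1_{\rm loc}$ convergence of psh functions to a continuous limit implies that $e^{-\Psi_N}\to e^{-H}$ in $L^1_{\rm loc}$.

Fix $v\in\C^n$ and $R>2|v|+2$. Let $0\le\chi\le1$ be a cutoff supported in $B_R$, equal to $1$ on $B_{R/2}$, with $|d\chi|\le C/R$. Let $\xi_N$ be the section with rescaled function $\chi k_v$. Since $\varphi\ge\psi$ almost everywhere,
$$\limsup\|\xi_N\|^2\le\rho(0)\int|k_v|^2e^{-H}=\rho(0)k_v(v).$$
By \eqref{hor} there are holomorphic sections $S_N$ with
$$\limsup\int|\xi_N-S_N|^2e^{-N\psi}\omega_0^n\le CR^{-2}\int|k_v|^2e^{-H},$$
where $C$ is independent of $R$. Hence $\limsup\|S_N\|\le(\rho(0)k_v(v))^{1/2}+C_v/R$.

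The rescaled function of $\xi_N-S_N$ is holomorphic on $|w-v|<1$, where $\Psi_N$ is bounded above. So the rescaled function $g_N$ of $S_N$ satisfies $\limsup|g_N(v)-k_v(v)|\le C_v/R$. Now $K_N(v,v)\ge|g_N(v)|^2/\|S_N\|^2$. Letting $N\to\infty$ and then $R\to\infty$, and using Lemma \ref{UP}, we get
$$K_N(v,v)\to k_v(v)/\rho(0)\qquad\text{for every }v\in\C^n.$$
At $v=0$ this is the first assertion of the theorem.

Finally, the functions $K_N(w,v)$ are holomorphic in $(w,\bar v)$ and locally uniformly bounded. Any limit of them is determined by its values on the diagonal. So they converge to $k_v(w)/\rho(0)$ with all derivatives, and
$$\frac{\partial^2u_N}{\partial z_j\partial\bar z_k}(x)=\frac{\partial^2}{\partial w_j\partial\bar w_k}\log K_N(w,w)\Big|_{w=0}\longrightarrow H_{j\bar k}.$$
This is the second assertion. \qed

\begin{thebibliography}{HKSX}
\bibitem[ABC]{ABC} G. Alberti, S. Bianchini and G. Crippa, On the $L^p$-differentiability of certain classes of functions, Rev. Mat. Iberoam. 30 (2014), 349--367.
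\bibitem[BT]{BT} E. Bedford and B. A. Taylor, A new capacity for plurisubharmonic functions, Acta Math. 149 (1982).
\bibitem[Be]{Be} R. Berman, Bergman kernels and equilibrium measures for line bundles over projective manifolds, Amer. J. Math. 131 (2009).
\bibitem[BBW]{BBW} R. Berman, S. Boucksom and D. Witt Nystr\"om, Fekete points and convergence towards equilibrium measures on complex manifolds, Acta Math. 207 (2011).
\bibitem[BD]{BD} Z. B\l ocki and T. Darvas, Sharp $C^{1,\bar1}$ estimates in K\"ahler quantization and non-pluripolar Radon measures, arXiv:2602.03111.
\bibitem[BEGZ]{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, Monge--Amp\`ere equations in big cohomology classes, Acta Math. 205 (2010).
\bibitem[C]{C} D. Catlin, The Bergman kernel and a theorem of Tian, in: Analysis and geometry in several complex variables (Katata, 1997), Birkh\"auser, 1999.
\bibitem[DLM]{DLM} X. Dai, K. Liu and X. Ma, On the asymptotic expansion of Bergman kernel, J. Differential Geom. 72 (2006).
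\bibitem[DDL1]{DDL1} T. Darvas, E. Di Nezza and C. H. Lu, The metric geometry of singularity types, J. Reine Angew. Math. 771 (2021).
\bibitem[DDL2]{DDL2} T. Darvas, E. Di Nezza and C. H. Lu, Relative pluripotential theory on compact K\"ahler manifolds, arXiv:2303.11584.
\bibitem[DX]{DX} T. Darvas and M. Xia, The volume of pseudoeffective line bundles and partial equilibrium, Geom. Topol. 28 (2024).
\bibitem[D]{D} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem[DK]{DK} J.-P. Demailly and J. Koll\'ar, Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).
\bibitem[DMN]{DMN} T.-C. Dinh, X. Ma and V.-A. Nguy\^en, On the asymptotic behavior of Bergman kernels for positive line bundles, Pacific J. Math. 289 (2017).
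\bibitem[HKSX]{HKSX} H. Hezari, C. Kelleher, S. Seto and H. Xu, Asymptotic expansion of the Bergman kernel via perturbation of the Bargmann--Fock model, J. Geom. Anal. 26 (2016).
\bibitem[HM]{HM} C.-Y. Hsiao and G. Marinescu, Asymptotics of spectral function of lower energy forms and Bergman kernel of semi-positive and big line bundles, Comm. Anal. Geom. 22 (2014).
\bibitem[L]{L} Z. Lu, On the lower order terms of the asymptotic expansion of Tian--Yau--Zelditch, Amer. J. Math. 122 (2000).
\bibitem[MM]{MM} X. Ma and G. Marinescu, Holomorphic Morse inequalities and Bergman kernels, Progr. Math. 254, Birkh\"auser, 2007.
\bibitem[MNT]{MNT} A. M\'at\'e, P. Nevai and V. Totik, Szeg\H o's extremum problem on the unit circle, Ann. of Math. 134 (1991).
\bibitem[P]{P} D. Popovici, Regularization of currents with mass control and singular Morse inequalities, J. Differential Geom. 80 (2008).
\bibitem[RSV]{RSV} O. Rouby, J. Sj\"ostrand and S. V\~u Ng\d{o}c, Analytic Bergman operators in the semiclassical limit, Duke Math. J. 169 (2020).
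\bibitem[T]{T} G. Tian, On a set of polarized K\"ahler metrics on algebraic manifolds, J. Differential Geom. 32 (1990).
\bibitem[Tr]{Tr} H. Triebel, Interpolation theory, function spaces, differential operators, North-Holland, 1978.
\bibitem[WN]{WN} D. Witt Nystr\"om, Monotonicity of non-pluripolar Monge--Amp\`ere masses, Indiana Univ. Math. J. 68 (2019).
\bibitem[X]{X} H. Xu, Asymptotic properties of Bergman kernels for potentials with Gevrey regularity, arXiv:1808.02769.
\bibitem[Z]{Z} S. Zelditch, Szeg\H o kernels and a theorem of Tian, Internat. Math. Res. Notices 1998, no. 6, 317--331.
\bibitem[Zh]{Zh} S. Zhou, On the convergence rate of Bergman metrics, arXiv:2112.08883.
\end{thebibliography}

\end{document}
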